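# The Chow rings of $\mathcal A_4$ and $\mathcal A_5$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the rational Chow ring of the moduli space $\mathcal A_g$ of principally polarized abelian varieties is generated by the Chern classes of the Hodge bundle for $g=4$ and $g=5$. This determines both rings. The statement was known for $g\le3$ and is false for $g=6$.

## 1. Introduction

We work over $\mathbb C$, with rational coefficients. The tautological ring $R^*(\mathcal A_g)\subset CH^*(\mathcal A_g)$ is generated by the Chern classes $\lambda_i$ of the Hodge bundle $\mathbb E$. Van der Geer [vdG1] showed that its relations are generated by $\lambda_g=0$ and $c(\mathbb E)c(\mathbb E^\vee)=1$.

**Previous results.**

- Van der Geer [vdG2] proved $CH^*(\mathcal A_g)=R^*(\mathcal A_g)$ for $g\le3$. Bishop [Bi] recently computed the integral Chow ring of $\mathcal A_3$.
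- Canning, Oprea and Pandharipande [COP2, Theorem 5] proved that $[\mathcal A_1\times\mathcal A_5]\in CH^5(\mathcal A_6)$ is not tautological.
- For $g=4,5$, all algebraic classes are tautological *in cohomology*, by work of Taïbi ([HT], [COP2, Proposition 7]). In the Chow ring, even the cases of $[\mathcal A_1\times\mathcal A_3]$ and $[\mathcal A_1\times\mathcal A_4]$ are left open in [COP2].

To our knowledge, $CH^*(\mathcal A_g)$ was not known to be finite-dimensional for any $g\ge4$.

**Theorem A.** *For $g\le5$ we have $CH^*(\mathcal A_g)=R^*(\mathcal A_g)$, and the cycle class map is injective. Thus, with $\mu=\lambda_1\lambda_3-\lambda_1^4/8$,*
$$CH^*(\mathcal A_4)=\frac{\mathbb Q[\lambda_1,\lambda_3]}{(\mu,\ \lambda_3^2)},\qquad CH^*(\mathcal A_5)=\frac{\mathbb Q[\lambda_1,\lambda_3]}{(\lambda_3^2-\lambda_1^2\mu,\ \mu^2)}.$$

**Theorem B.** *For every nonsingular projective toroidal compactification $\overline{\mathcal A}_4$, the cycle class map $CH^*(\overline{\mathcal A}_4)\to H^*(\overline{\mathcal A}_4)$ is an isomorphism.*

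Theorem A has three immediate consequences.

1. By [COP2, Proposition 2], $[\mathcal A_1\times\mathcal A_3]=20\lambda_3$ and $[\mathcal A_1\times\mathcal A_4]=11\lambda_4$ in the Chow ring.
2. The socle and vanishing conjectures [COP2, Conjectures 10 and 12] hold for $g\le5$.
3. The modularity conjecture for Noether–Lefschetz cycles, proved in cohomology in [GGI], holds in the Chow ring for $g=4,5$.

**Method.** We share a general strategy of stratification and excision with the computation in [COP1] of the Chow ring of the moduli space of degree 2 K3 surfaces. There the moduli space is described by plane sextics. Loci with prescribed singularities are dominated by linear spaces over simple equivariant bases. The pieces are assembled by excision and compared with lowest weight homology.

Here the Prym map leads to sextics with four double points and a self-dual sheaf. The singularity conditions become linear once the sextic is replaced by a symmetric matrix with that determinant. Generically this is the conic bundle model of Farkas and Verra [FV], but we must control every degenerate stratum. We treat the boundary of the Prym moduli space by a finite Fourier transform.

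Sections 2–5 use no automorphic input. Section 6 quotes results of Taïbi that rest on Arthur's classification. The last outstanding ingredient of that classification, the weighted fundamental lemma, is proved in the preprint [HD].

## 2. A generation property

Stacks are of finite type with affine stabilizers, and are given their reduced structure. We use the Chow groups of [Kr]. Proper morphisms are assumed to be of Deligne–Mumford (DM) type. Pushforward along a proper surjection is surjective [BS, Appendix B].

Let $X$ be a stack and $Y$ an algebraic space of finite type. Call a class on $X\times Y$ *abelian* if it is a sum of composite correspondences $\gamma\circ\beta$, where $\gamma\in CH(X\times P)$, $\beta\in CH(P\times Y)$, and $P$ is a product of smooth projective curves, possibly a point. Abelian classes are preserved by flat pullback, proper pushforward and Chern classes in the variable $X$.

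We say that $X$ *has (Ab)* if every class on $X\times Y$ is abelian, for every $Y$. This weakens the Chow–Künneth generation property of [BS, CL], in which $P$ is a point. Compare also [Vi].

**Lemma 2.1.**

(a) *Points and smooth projective curves have (Ab). The property passes to open substacks. It holds for a stack if it holds for all strata of a finite stratification.*

(b) *It descends along proper surjections. A separated DM stack has (Ab) if and only if its coarse space does.*

(c) *It is preserved by products of separated DM stacks.*

(d) *It ascends along affine bundles, Grassmann bundles, and torsors under the unit group of a finite-dimensional algebra.*

(e) *It descends along affine bundles and torsors under linear algebraic groups.*

*Proof.* For (a), use the diagonal of the curve, and excision. For (b), use surjectivity of pushforward, which is an isomorphism for the coarse space. For (c), pass to coarse spaces and apply the definition to the two factors in turn.

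In (d), the Chow groups upstairs are generated by pullbacks and Chern classes. A torsor under a unit group is open in a vector bundle.

In (e), pullback to an affine bundle is an isomorphism. For a $\mathbb G_m$-torsor, pullback is surjective and its kernel is the image of $c_1$, so descending induction on the dimension of a class applies. This proves (e) for connected solvable groups. For a general torsor $X'\to X$, take a Borel subgroup $B$ and apply (b) to $X'/B\to X$. ∎

We use this lemma mostly without comment.

**Lemma 2.2.** *Let a linear algebraic group $G$ act on a variety $V$. Suppose that some subvariety of dimension at most one, possibly reducible, meets every orbit. If $K$ is the total space of the kernel of an equivariant map of vector bundles on $V$, then $[K/G]$ has (Ab).*

*Proof.* The hypothesis passes to invariant locally closed subsets. Stratifying by rank, it suffices to treat $[V/G]$. By Noetherian induction, it suffices to find a nonempty open substack with (Ab).

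Some nonempty open substack is a gerbe over a point or a smooth curve $Q$. Shrink $Q$ and make a finite surjective base change. Spreading out from the geometric generic point, we may assume that the gerbe is $BH$, where the smooth affine group scheme $H/Q$ has a split connected solvable subgroup $H'$ with $H/H'$ projective. Then $Q\to BH'$ is a tower of $\mathbb G_a$- and $\mathbb G_m$-torsors, and $BH'\to BH$ is a proper surjection. ∎

By Canning and Larson [CL], who build on work of Keel and Belorousski, $\overline{\mathcal M}_{h,n}$ has the Chow–Künneth generation property, hence (Ab), when
$$h=0;\qquad h=1,\ n\le10;\qquad h=2,\ n\le9;\qquad h\ge3,\ 2h+n\le14.\tag{1}$$
In this range, for $h\ge2$, the $n$-th fibre power $\mathcal C_h^n$ of the universal smooth curve has (Ab), since it is a proper image of an open substack of $\overline{\mathcal M}_{h,n}$. Likewise the fibre power $\mathcal E^n$ of the universal elliptic curve has (Ab) for $n\le9$.

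## 3. Ramified double covers

Let $n>0$ be even, with $2h-2+n>0$. Let $\mathcal R_{h,n}$ be the stack of double covers of a smooth curve $C$ of genus $h$, branched at $n$ ordered points $p_i$. Such a cover is given by a square root $L$ of $\mathcal O(\sum p_i)$.

**Proposition 3.1.** *If $h\le4$ and $2h+n\le12$, then $\mathcal R_{h,n}$ has (Ab). So does the closed locus in $\mathcal R_{5,2}$ where $C$ has gonality at most 3.*

We first treat hyperelliptic curves. Let $\mathcal W_{k,a}$ be the stack of smooth connected double covers of a fixed $\mathbb P^1$, of genus $k$, with $a$ marked points that may coincide.

**Lemma 3.2.** *$\mathcal W_{k,a}$ has (Ab) if $a\le2k+3$, or if $k\le1$ and $a\le8$.*

*Proof.* The stack is the quotient by $\mathbb G_m$ of the space of squarefree binary forms $f$ of degree $2k+2$, together with points $(x_j,y_j)$ of the total space of $\mathcal O(k+1)$ satisfying $y_j^2=f(x_j)$.

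Suppose $a\le2k+3$. Where the $x_j$ are distinct, these are independent affine-linear conditions on $f$. This locus is therefore open in an affine bundle over an open subset of a power of the total space. The complement is a finite image of copies of $\mathcal W_{k,a-1}$, and we use induction.

For $k=0$, the stack is the quotient by $PGL_2$ of an open subset of $\mathbb P^5\times(\mathbb P^1)^a$. For $k=1$ and $a\ge1$, take the first point as origin. The other points and the degree 2 line bundle give a point of $\mathcal E^a$, and $\mathcal W_{1,a}$ is open in a projective bundle over $\mathcal E^a$. ∎

*Proof of Proposition 3.1.* For $h=0$ the coarse space is $M_{0,n}$. For $h=1$, take $p_1$ as origin. The data $(L,p_2,\dots,p_{n-1})$ determine $p_n$, so the coarse space is open in that of $\mathcal E^{n-1}$, and $n-1\le9$.

Let $h\ge2$, and let $\mathcal T\subset\mathcal M_{h,n}$ be the locus of gonality at most 3. For $h\le4$ it is all of $\mathcal M_{h,n}$, and has (Ab) by (1). For $(h,n)=(5,2)$, its hyperelliptic part has (Ab) by Lemma 3.2. The remaining curves are the smooth members of the very ample system $|5H-2E|$ on the blown-up plane $\mathbb F_1$, modulo $\operatorname{Aut}\mathbb F_1$. Two distinct points impose independent conditions on this system. So $\mathcal T$ has (Ab) in all cases.

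**Step 1: a Fourier transform.** Let $\rho:\mathcal S\to\mathcal T$ be the finite étale cover parametrizing isomorphism classes of square roots $L$. It suffices to prove (Ab) for $\mathcal S$.

Let $\mathcal D\to\mathcal T$ parametrize connected *étale* double covers $\pi:\widetilde C\to C$ with a lift $\tilde p_i$ of each $p_i$. This is a finite étale cover. Its fibre has $2^{n-1}$ points for each nonzero $\alpha\in JC[2]$. Let $\iota_j$ be the involution of $\mathcal D$ that replaces $\tilde p_j$ by its conjugate. Call a class on $\mathcal D\times Y$ *odd* if every $\iota_j$ acts on it by $-1$.

The kernel of the norm $J\widetilde C\to JC$ has two components. The difference of two conjugate points lies in the non-identity component. For $\alpha'\in JC[2]$, the component of $\pi^*\alpha'$ is given by the Weil pairing $\langle\alpha,\alpha'\rangle\in\{\pm1\}$. See [Mu].

Define a locally constant function $\varepsilon=\pm1$ on $\mathcal D\times_{\mathcal T}\mathcal S$ as the component of $\pi^*L^{-1}(\sum\tilde p_i)$. Pulling back, multiplying by $\varepsilon$ and pushing forward gives operators
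$$\Phi:CH(\mathcal S\times Y)\to CH(\mathcal D\times Y),\qquad\Psi:CH(\mathcal D\times Y)\to CH(\mathcal S\times Y).$$
They preserve abelian classes, and the image of $\Phi$ is odd. The value of the kernel of $\Psi\Phi$ at $(L,L')$ is $2^{n-1}\sum_{\alpha\ne0}\langle\alpha,L'L^{-1}\rangle$. Hence
$$\Psi\Phi=2^{n-1}(4^h-\rho^*\rho_*).$$
Since $\mathcal T$ has (Ab), it remains to show that odd classes are abelian.

The stack $\mathcal D$ is open in the $n$-th fibre power $\widetilde{\mathcal C}^n$ of the universal étale double cover. Taking odd parts is exact. We may therefore work on $\widetilde{\mathcal C}^n$, treat hyperelliptic and non-hyperelliptic $C$ separately, and make proper surjective base changes.

**Step 2: $C$ is hyperelliptic.** Here $\widetilde C=X_1\times_{\mathbb P^1}X_2$, where the $X_i$ are double covers of $\mathbb P^1$ with disjoint branch loci and genera $k_1+k_2=h-1$ [Mu]. Order the two factors.

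A character of $\operatorname{Gal}(\widetilde C/\mathbb P^1)=(\mathbb Z/2)^2$ that is nontrivial on $\operatorname{Gal}(\widetilde C/C)$ is trivial on some $\operatorname{Gal}(\widetilde C/X_i)$. So each odd class is a sum of pullbacks from the families of products $X_{i_1}\times\dots\times X_{i_n}$.

The total space of such a family is the quotient by $PGL_2$ of an open substack of $\mathcal W_{k_1,a}\times\mathcal W_{k_2,n-a}$. We always have $n\le8$. If some $k_i\ge2$, then $h\ge3$ and $n\le6$. So Lemma 3.2 applies.

**Step 3: $C$ is not hyperelliptic.** Choosing a $g^1_3$ on $C$ is a proper surjective base change. Recillas' construction ([Re], [Do, §2]) identifies the moduli space of pairs $(\widetilde C\to C,g^1_3)$ with that of pairs $(X,g^1_4)$, where $X$ is smooth of genus $h-1$, the pencil is base point free, and each of its members has a point of multiplicity one. Explicitly, put
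$$W=\{(x_1,\dots,x_4)\in X^4:\textstyle\sum x_i\in g^1_4\}.$$
Then $X=W/S_3$, $\widetilde C=W/(S_2\times S_2)$ and $C=W/(S_2\wr S_2)$. The maps from $W$ to $X$ and to $\widetilde C$ are finite and flat, also in families.

Pull an odd class back to the family of products $W^n$. It transforms under each copy of $S_2\wr S_2$ by the character with kernel $S_2\times S_2$. This character induces the standard three-dimensional representation of $S_4$, which is spanned by translates of an $S_3$-invariant vector. So the pullback is a combination of $S_4^n$-translates of classes pulled back from the family of products $X^n$.

It remains to prove (Ab) for the total space of that family. Let $\mathcal L$ be the line bundle of the pencil.

- If $h=3$, write $\mathcal L=K_X(x+x')$. The total space is a proper image of an open substack of a Grassmann bundle over $\mathcal C_2^{n+2}$, with $n+2\le8$.
- If $h=4$, the stratum $\mathcal L=K_X$ is open in a Grassmann bundle over $\mathcal C_3^n$. Elsewhere $h^0(\mathcal L)=2$. Writing $\mathcal L=\mathcal O(x_1+\dots+x_4)$ exhibits this stratum as a proper image of an open substack of $\mathcal C_3^{n+4}$, with $n+4\le8$.
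- If $h=5$, then $h^0(\mathcal L)=2$. Otherwise $\mathcal L=2g^1_2$ by Clifford's theorem, and the pencil has a member of the form $2D$. So $\mathcal L=K_X(-x-x')$, and the total space is a proper image of an open substack of $\mathcal C_4^4$.

All these cases lie in the range (1). ∎

## 4. Covers of curves of genus six

Let $\mathcal B_g$ be the stack of double covers $\widetilde C\to C$ of stable curves of genus $g$ satisfying Beauville's condition $(*)$ [Be1]. This means that $\widetilde C$ is connected, the fixed points of the involution are exactly the nodes, and the branches at a node are not exchanged. The condition is open in families, and smooth covers are dense in $\mathcal B_g$.

Write $\mathcal O_{\widetilde C}=\mathcal O_C\oplus\eta$. The sheaf $\eta$ is torsion-free of rank one. Multiplication gives a symmetric pairing $b:\eta\otimes\eta\to\mathcal O_C$ that is *perfect*: it identifies $\eta$ with $\mathcal Hom(\eta,\mathcal O_C)$.

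Let $\mathcal P\subset\mathcal B_6$ be the open substack where $C$ is irreducible with at most one node, and its normalization $N$ has gonality at least 4.

**Proposition 4.1.** *$\mathcal P$ has (Ab).*

We separate off two closed loci. On the first, $C$ has an involution whose quotient has arithmetic genus one. On the second, $N$ has a $g^2_5$. In the latter case $C$ is a smooth plane quintic, because a genus five curve with a $g^2_5$ has a $g^1_3$. Let $\mathcal P^\circ$ be the complement of both loci.

### 4.1. Bielliptic curves

Choosing the involution is a finite cover of the first locus. Since $N$ is not hyperelliptic, the quotient $E$ is smooth, and the involution exchanges the branches at the node if there is one. Normalizing gives a tower of double covers $\widetilde N\to N\to E$. Let $D\subset E$ be the branch divisor of $N\to E$. In the nodal case, let $x\in E\setminus D$ be the image of the node.

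Such towers correspond to representations of the fundamental group of the punctured curve $E$ in the dihedral group $S_2\wr S_2$. The local monodromy is a noncentral involution along $D$, and the central involution at $x$.

Compose with an automorphism exchanging the two classes of noncentral involutions. This is the bigonal construction [Do, §2]. It identifies our stack with a union of components of the stack of towers $X\to E'\to E$ of the following kind. The double cover $E'\to E$ is étale, possibly disconnected. The double cover $X\to E'$ is branched at one point above each point of $D$, and along the fibre $\xi$ above $x$. In the smooth case put $\xi=0$.

Choose a point of $E'$, lying above $x$ in the nodal case. This is a proper surjective base change. The cover $X\to E'$ is given by a line bundle $L$ of total degree 5 and a divisor in $|L^2(-\xi)|$, subject to open conditions. The data $(E'\to E,L)$ with the chosen point are parametrized as follows.

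- If $E'$ is connected, by the universal elliptic curve over $Y_1(2)$.
- If $E'$ is disconnected and $L$ has positive degree on both components, by $\mathcal E^2$.
- If $L$ has degree zero on a component, then $\xi=0$ and $L$ is 2-torsion there. The parameter space is $\mathcal E$ or the universal elliptic curve over $Y_1(2)$.

The coarse space of the universal curve over $Y_1(2)$ is a rational surface. It has (Ab), being a union of an open subset of the plane, curves and points. On each component of $E'$ where $\deg L>0$, the bundle $L^2(-\xi)$ has positive degree. So the divisor ranges over an open subset of a product of projective bundles. This proves (Ab) for the first locus.

### 4.2. Symmetric resolutions and plane quintics

The next lemma is a form of a classical result of Dixon and Catanese; see [Be2].

Let $\Gamma=\{f=0\}$ be an integral plane curve of degree $d$. Let $F$ be a rank one torsion-free sheaf on $\Gamma$ with a perfect symmetric pairing $b:F\otimes F\to\mathcal O_\Gamma$. Minimal generators of $\bigoplus_nH^0(F(n))$ give a surjection
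$$p:M=\bigoplus_{i=1}^r\mathcal O_{\mathbb P^2}(-a_i)\to F,\qquad a_1\le\dots\le a_r.$$
We call $M$ the *type* of $F$. A matrix of forms is *minimal* if it has no nonzero constant entry.

**Lemma 4.2.** *The symmetric forms $B$ on $M$ lifting $p^*b$ form a torsor under $H^0(\operatorname{Sym}^2(M^\vee)(-d))$. For each lift, $A=fB^{-1}$ is a minimal symmetric matrix of forms, $\det A\in\mathbb C^*f$, and*
$$0\to M^\vee(-d)\xrightarrow{A}M\xrightarrow{p}F\to0$$
*is exact. Conversely, every minimal symmetric $A$ with $\det A\in\mathbb C^*f$ arises in this way from $F=\operatorname{coker}A$.*

*Proof.* The first claim follows from $H^1(\mathcal O_{\mathbb P^2}(n))=0$.

The kernel $K$ of $p$ is a sum of line bundles, by Horrocks' criterion. The form $B(K,M)$ is divisible by $f$, which gives $\varphi=B/f:K\to M^\vee(-d)$. By symmetry, $(\varphi,\varphi^t)$ is a map from the resolution $K\to M$ to its dual $M^\vee(-d)\to K^\vee(-d)$. On cokernels it induces
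$$b:F\xrightarrow{\ \sim\ }\mathcal Hom(F,\mathcal O_\Gamma)=\mathcal Ext^1(F,\mathcal O(-d)).$$
Both resolutions are minimal, so $\varphi$ is an isomorphism. Its inverse is $A$. The determinant is a multiple of $f$ by a scalar because $F$ has rank one on $\Gamma$.

Conversely, $fA^{-1}$ induces a pairing on $\operatorname{coker}A$. It is perfect because the corresponding map of resolutions is the identity. ∎

Consider a flat family of triples $(f,F,b)$ over a reduced stack $T$. Stratify $T$ by the numbers $h^0(F(n))$, and then by the ranks of the multiplication maps. This gives finitely many strata $T_M$ of constant type.

Let $\operatorname{Res}(T_M)\to T_M$ parametrize the choices of $(p,B)$. To choose $p$ is to choose a frame of the vector bundle of new generators in each degree, and then to lift it. So this morphism is a tower of $GL$-torsors and affine bundles. Therefore
$$T\text{ has (Ab) if every }\operatorname{Res}(T_M)\text{ has (Ab).}\tag{2}$$

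Apply this to the stack of smooth quintic forms $f$ with a connected étale double cover, taking $F=\eta$. By Lemma 4.2, $\operatorname{Res}(T_M)$ is open in the product of $\mathbb G_m$ and the vector space of minimal symmetric matrices. Forgetting the scale of $f$ and the coordinates gives (Ab) for the plane quintic locus.

### 4.3. Plane sextics

We now prove (Ab) for $\mathcal P^\circ$.

**Step 1: plane models.** In the compactified Jacobian of degree 6 over $\mathcal P^\circ$ [AK], consider the closed locus $h^0\ge3$. It is proper over $\mathcal P^\circ$. It is surjective, because every smooth curve of genus six has a $g^2_6$.

A non-invertible sheaf in this locus would give a $g^2_5$ on $N$. So would a base point or a fourth section. Each point therefore gives a morphism $C\to\mathbb P^2$ of degree 6. This morphism is birational onto its image: otherwise it covers a conic or a cubic, so that $N$ has gonality at most 3 or $C$ lies in the bielliptic locus. The image $\Gamma=\{f=0\}$ has only double points, as projection from a worse point would give gonality at most 3.

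Let $Z\subset\mathbb P^2$ be defined by the conductor $I\subset\mathcal O_\Gamma$ of $C\to\Gamma$. Near a point of $Z$ there are formal coordinates $x,y$ and an integer $m\ge1$ such that, with $\Lambda=\mathbb C[[x]]$ and $z=x^m$,
$$f=\text{unit}\cdot(y^2-z^2u(x)),\qquad\mathcal O_\Gamma=\Lambda\oplus\Lambda y,\qquad\mathcal O_C=\Lambda\oplus\Lambda w,\quad w=y/z.\tag{3}$$
Indeed, every partial normalization of a double point has this form. We have $I_Z=(y,z)$ and $I=z\mathcal O_C$. So $Z$ is curvilinear of length $10-6=4$, and $f\in I_Z^2$. By Bézout's theorem, $Z$ is not contained in a line. The scheme $Z$ varies flatly in families, because $\mathcal O_C/\mathcal O_\Gamma$ is flat and locally cyclic.

Put $R=\mathcal O_Z$, a product of rings $\mathbb C[x]/(x^m)$. It has finitely many ideals. Each ideal and its linear dual are cyclic modules, and a cyclic module has finitely many $R^*$-orbits. Hence
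$$R^*\text{ has finitely many orbits on the lines, and on the hyperplanes, of any ideal of }R.\tag{4}$$

Trivialize $\mathcal O_Z(1)$ by a linear form. The linear forms then map onto a hyperplane $H\subset R$ containing $1$. The pair $(R,H)$, with $H$ taken modulo $R^*$, determines $Z$ up to projective equivalence. By (4) there are finitely many possibilities. By Lemma 2.1(a) and (e), we may fix $Z$.

Let $\sigma:S\to\mathbb P^2$ be the blowup of $Z$, with exceptional Cartier divisor $E$. Take any integral sextic with only double points and equation $f\in I_Z^2$. Weierstrass preparation and completion of the square put $f$ in the form (3). So $C_f=\sigma^*\Gamma-2E$ is its partial normalization with conductor $Z$.

We are thus reduced to proving (Ab) for the stack $\mathcal G$ of triples $(f,\eta,b)$, with $f$ as above and $(C_f,\eta,b)\in\mathcal P^\circ$.

**Step 2: descending $\eta$ to $\Gamma$.** Locally, $\eta$ is free of rank two over $\Lambda$. Let $\beta$ be the coefficient of $w$ in $b$. This coefficient functional generates $\operatorname{Hom}_\Lambda(\mathcal O_C,\Lambda)$ as an $\mathcal O_C$-module. So perfectness of $b$ is equivalent to unimodularity of $\beta$. The same criterion holds on $\Gamma$, with the coefficient of $y$.

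It follows that $b$ induces a nondegenerate form on the free rank two $R$-module $\eta/I\eta$, with values in the invertible $R$-module $\mathcal O_C/\mathcal O_\Gamma$. At each point of $Z$ it has two isotropic direct summands of rank one. Choosing such a summand $\ell\subset\eta/I\eta$ defines a finite étale surjection $T\to\mathcal G$.

Let $F\subset\eta$ be the preimage of $\ell$. It is a sheaf on $\Gamma$, flat in families. Take a local $\Lambda$-basis $e,e'$ of $\eta$ with $e$ generating $\ell$. Then $e,ze'$ is a basis of $F$, on which $\beta/z$ is integral and unimodular. So $b$ restricts to a perfect pairing $F\otimes F\to\mathcal O_\Gamma$.

By (2), it suffices to prove (Ab) for each $\operatorname{Res}(T_M)$.

**Step 3: the singularity conditions are linear.** Let $V_M$ be the smooth variety of invertible quotients $v:M|_Z\to Q$. Let $K_M$ be the variety of pairs $(v,A)$, where $A\in H^0(\operatorname{Sym}^2(M)(6))$ is minimal and lies in the image sheaf of $\operatorname{Sym}^2(\ker(M\to Q))(6)$. In a local basis $e_1,\dots,e_r$ of $M$ with $v(e_j)=0$ for $j\ge2$, the condition reads
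$$A_{11}\in I_Z^2,\qquad A_{1j}\in I_Z\quad(j\ge2).\tag{5}$$
Thus $K_M$ is the kernel of an $\operatorname{Aut}M$-equivariant map of vector bundles on $V_M$.

*Claim. $\operatorname{Res}(T_M)$ is isomorphic to an open subset of $K_M\times\mathbb G_m$.*

Given $v$, let $\widetilde M=\ker(\sigma^*M\to\sigma^*Q)\otimes\mathcal O(E)$. This is a vector bundle on $S$. In the chart $y=zw$ it has the basis $e_1,e_2/z,\dots,e_r/z$. Put
$$D=\operatorname{diag}(1,z,\dots,z),\qquad\widetilde A=DAD/z^2,\qquad\widetilde B=D^{-1}BD^{-1}.$$
Then $AB=f$ gives $\widetilde A\widetilde B=f/z^2$, which is an equation of $C=C_f$.

A point of $\operatorname{Res}(T_M)$ gives the matrix $A$, the quotient $v:M\to F\to\ell$, and the scalar $c=f/\det A$. We check (5). Since $vA=0$, all $A_{1j}$ lie in $I_Z$.

The kernel $z\eta$ of $F\to\ell$ is generated by $Ie_1,e_2,\dots,e_r$. So $p$ extends to a surjection $\widetilde M\to\eta$. For $j,k\ge2$ we also get $b(e_1,e_j)\in I$ and $b(e_j,e_k)\in I^2$. As $f\in I_Z^2$, this gives $B_{1j}\in I_Z$ and $B_{jk}\in I_Z^2$. Hence $\widetilde B$ is regular, and it lifts $b$ to $\widetilde M$.

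The first row of $\widetilde A\widetilde B=f/z^2$ now shows that every $\widetilde A_{11}\widetilde B_{1k}$ is regular. If all $\widetilde B_{1k}$ were divisible by $x$, perfectness of $b$ would give $e_1\in x\eta$. This is impossible, because $e_1$ generates the summand $\ell$. So $A_{11}/z^2$ has no pole along $x=0$. Equivalently, $A_{11}$ has order at least $2m$ when $x,y$ have weights $1,m$. That is, $A_{11}\in(y,x^m)^2$, which proves (5).

Conversely, take $(v,A,c)\in K_M\times\mathbb G_m$ such that $f=c\det A$ defines an integral sextic with only double points. By (5), we have $f\in I_Z^2$, and $\widetilde A$ defines a symmetric map $\widetilde M^\vee(-C)\to\widetilde M$ whose determinant cuts out $C=C_f$. Its cokernel $\eta$ is torsion-free of rank one on $C$, with a perfect pairing $b$ induced by $\widetilde B$. This defines a flat family of double covers $\operatorname{Spec}(\mathcal O_C\oplus\eta)$. We impose the open condition that the cover belongs to $\mathcal P^\circ$.

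The natural map $F=\operatorname{coker}A\to\eta$ preserves the pairings and is injective. Since $b(I\eta,F)\subset I\subset\mathcal O_\Gamma$, perfectness on $F$ gives $I\eta\subset F$. The module $\ell=F/I\eta$ is isotropic and locally generated by $e_1$. The forms $\beta$ on $\eta$ and $\beta/z$ on $F$ are both unimodular, so $\eta/F$ has local length $m$. Hence $\ell$ also has local length $m$. It is therefore a free direct summand of rank one, and $M\to\ell$ is the quotient $v$. We obtain a point of $\operatorname{Res}(T_M)$.

These constructions are mutually inverse on points. Indeed, the surjection $\widetilde M\to\eta$ found above identifies $\eta$ with $\operatorname{coker}\widetilde A$, as both are torsion-free of rank one. Both constructions define morphisms between reduced separated algebraic spaces, so the Claim follows.

**Step 4: only three types occur.** Since $H^0(F)\subset H^0(\eta)=0$, all $a_i\ge1$. The entry $A_{ij}$ has degree $6-a_i-a_j$, so $\sum a_i=3r-3$. In particular $a_1\le2$.

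We have $a_i+a_{r+2-i}\le5$ for $2\le i\le r$. Otherwise, by minimality, $A$ has a zero block of size $(r-i+1)\times(i-1)$, and its determinant is reducible or zero. Summing these inequalities gives $r\le2a_1+1$. The remaining possibilities for $(a_i)$ are
$$(1,2),\quad(2,2,2),\quad(2,2,2,3),\qquad(1,1,4),\quad(1,2,3),\quad(2,2,2,3,3).$$

In the last three cases, $r=2k+1$ and the lower right $k\times k$ block of $A$ vanishes. The cofactor of $A_{11}$ is then a square up to sign. So $b(e_1,e_1)=B_{11}|_\Gamma$ is a nonzero square, and the double cover splits over the generic point of $C$. But $\widetilde C$ is irreducible. So only the first three types occur, and
$$M=\mathcal O(-a)^{\oplus k}\oplus\mathcal O(-a-1)^{\oplus\epsilon},\qquad k\le3,\quad\epsilon\le1.$$

**Step 5: the orbits on $V_M$ depend on at most one parameter.** A point of $V_M$ is given by elements $v_1,\dots,v_k,v'\in R$ generating the unit ideal, up to a common unit. We take $v'=0$ if $\epsilon=0$. Its $\operatorname{Aut}M$-orbit is determined by the subspaces
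$$W=\langle v_1,\dots,v_k\rangle,\qquad W'=HW+\mathbb Cv',$$
up to simultaneous multiplication by $R^*$. Here $HW$ is the span of all products.

Let $J=RW$, one of finitely many ideals. A general element of $W$ generates $J$. Hence $HW$ has codimension at most one in $J$. There are three cases.

*Case $\dim J\le2$.* Adding a general element of $W$ makes $v'$ a unit, so we may assume $v'=1$. The subspaces $W\subset J$ form a variety of dimension at most one.

*Case $\dim J=3$.* By (4) there are finitely many orbits of $W$. For each, $\dim R/HW\le2$, so $W'$ depends on at most one parameter.

*Case $J=R$.* For each $W$ there are at most two choices of $W'$. By (4), we need only consider $\dim W=2$, and we may assume $1\in W$.

If $W$ is a subalgebra, it is spanned by $1$ and either an idempotent or an element of square zero. There are finitely many idempotents. The elements of square zero form a vector space of dimension at most two. So these $W$ depend on at most one parameter.

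If $W$ is not a subalgebra, its stabilizer in $R^*$ is $\mathbb C^*$. Indeed, a nonscalar $t$ with $tW=W$ would give $W=\langle1,t\rangle$ and $t^2\in W$. So the orbit of $W$ has dimension three in the four-dimensional Grassmannian. A curve transverse to one such orbit meets all the orbits in a dense open set. The complement has dimension at most three, so it contains finitely many such orbits.

Thus Lemma 2.2 applies, and $[K_M/\operatorname{Aut}M]$ has (Ab). By Lemma 2.1(d), so does $K_M$. With Step 3, this proves Proposition 4.1. ∎

## 5. The Prym map

**Theorem 5.1.** *$\mathcal A_g$ has (Ab) for $g\le5$.*

*Proof.* We use induction on $g$. The locus of products has (Ab), being a finite image of the stacks $\mathcal A_i\times\mathcal A_{g-i}$. The closure of the Jacobian locus has (Ab) by (1), being a proper image of the moduli of curves of compact type (one-pointed if $g=1$). Let $U$ be the complement of these two loci. It is empty for $g\le3$.

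For $g=4,5$ we use the following results of Beauville [Be1, §§5–6]; see also [DS]. The Prym map extends to a proper surjection onto $\mathcal A_g$ from the irreducible $3g$-dimensional space of allowable covers of stable curves of genus $g+1$. This space contains $\mathcal B_{g+1}$. The Prym variety of an allowable cover outside $\mathcal B_{g+1}$ is a Jacobian or a product. The same is true for étale covers of smooth curves of gonality at most 3 [Mu, Re].

So the preimage $\widetilde U$ of $U$ is open in $\mathcal B_{g+1}$, maps properly onto $U$, and contains no smooth curve of gonality at most 3.

Stratify the singular locus of $\mathcal B_{g+1}$ by the dual graph of $C$. If the vertices have genera $h_v$ and valences $n_v$, gluing gives a proper surjection from $\prod_v\mathcal R_{h_v,n_v}$ onto the stratum. Here each $n_v$ is positive and even, and
$$\sum_v(h_v+n_v/2-1)=g.$$
Every summand is positive, by stability. Hence $2h_v+n_v\le12$. Moreover $h_v\le4$, unless $g=5$ and $C$ is irreducible with one node. By Proposition 3.1, all singular strata but this one have (Ab).

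Let $g=5$. The rest of $\widetilde U$ consists of an open part of $\mathcal P$ and an open part of the one-nodal locus where $N$ has gonality at most 3. These have (Ab) by Propositions 4.1 and 3.1. So $\widetilde U$ has (Ab), and hence so does $U$.

Let $g=4$. It suffices to show that the closed locus of singular curves in $\widetilde U$ surjects onto $U$. A smooth curve of genus five and gonality greater than 3 is an intersection of three quadrics. The nets of quadrics defining smooth curves form the complement of the discriminant hypersurface in $Gr(3,15)$. This complement is affine, and so is its quotient by $PGL_5$, the coarse moduli space of these curves. Each fibre of $\widetilde U\to U$ is proper of dimension at least two, and quasi-finite over $\overline{\mathcal M}_5$. So it cannot consist of smooth curves alone. ∎

## 6. Comparison with cohomology

Say that a variety or separated DM stack *has (H)* if, for every $k$, the lowest weight Borel–Moore homology $W_{-k}H_k^{BM}$ is spanned by algebraic cycles. For odd $k$ this means that it vanishes. In the smooth case this is a condition on the pure cohomology $\bigoplus_kW_kH^k$.

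As in [COP1], we use that the excision sequence is right exact in lowest weight. So (H) can be checked on the strata of a stratification. It passes to quotients by finite groups and to torus torsors.

Let $\mathbb V_\nu$ be the symplectic local system on $\mathcal A_h$ of highest weight $\nu=(\nu_1\ge\dots\ge\nu_h)$. Let $\mathcal A_h^{Sat}$ be the Satake compactification.

**Theorem 6.1 (Taïbi).**

(i) *For $h\le5$, the pure cohomology of $\mathcal A_h$ is generated by the $\lambda$-classes.*

(ii) *If $\nu\ne0$ and $h+\nu_1\le5$, then $IH^*(\mathcal A_h^{Sat},\mathbb V_\nu)=0$.*

Part (i) follows from [HT, Theorems 17 and 32], as explained in the proof of [COP2, Proposition 7].

For (ii), the intersection cohomology is a sum over level one Arthur parameters $\bigoplus\pi_i[d_i]$ with infinitesimal character $\{0\}\cup\{\pm(\nu_j+h+1-j)\}_j$. See [Ta, Theorem 4.7.2], recalled in [CPT, §2]. If $h+\nu_1\le5$, each $\pi_i$ has motivic weight at most 10, so it is trivial by [ChL, Theorem F]. The $d_i$ are then odd. Since $0$ occurs only once, the parameter is $[2h+1]$, which forces $\nu=0$.

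Let $\overline{\mathcal A}_g$ be a nonsingular projective toroidal compactification. Let $\mathcal X_h^s$ be the $s$-th fibre power of the universal abelian variety over $\mathcal A_h$. The boundary of $\overline{\mathcal A}_g$ is stratified by finite quotients of torus torsors over $\mathcal X_h^{g-h}$, for $0\le h<g$ ([FC, Chapter IV], [CPT, §3]).

**Lemma 6.2.** *For $g\le5$, both $\overline{\mathcal A}_g$ and its boundary have (H).*

*Proof.* It suffices to treat $\mathcal X_h^s$ for $h+s\le5$. Let $\mathbb V$ be the standard local system. The Leray spectral sequence degenerates, so the graded pieces of the pure cohomology are
$$W_{p+q}H^p\big(\mathcal A_h,\textstyle\bigwedge^q(\mathbb V^{\oplus s})\big).$$
The irreducible summands of the coefficients are Tate twists of $\mathbb V_\nu$ with $\nu_1\le s$. The lowest weight cohomology of $\mathbb V_\nu$ is a quotient of its intersection cohomology. So by Theorem 6.1(ii), only the trivial summands contribute.

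By the invariant theory of the symplectic group, the trivial summands are generated in degree two, by the theta and Poincaré divisor classes. Now apply Theorem 6.1(i). ∎

The next argument combines a decomposition of the diagonal, in the style of Bloch and Srinivas, with Kimura's nilpotence theorem.

**Lemma 6.3.** *Let $X$ be the quotient of a smooth projective variety by a finite group, and suppose that $H^*(X)$ is spanned by algebraic classes. If an open subset $U\subset X$ has (Ab), then every homologically trivial class in $CH^*(X)$ restricts to zero on $U$.*

*Proof.* Let correspondences act from the second factor to the first. By (Ab), the restriction of the diagonal $\Delta$ to $U\times X$ is a sum $\sum\gamma_i\circ\beta_i$ of composites of homogeneous classes, through products of curves $P_i$.

Extend each $\gamma_i$ to $X\times P_i$. We obtain an endomorphism $\phi=uv$ of the Chow motive $\mathfrak h(X)$, which factors as
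$$\mathfrak h(X)\xrightarrow{\ v\ }\mathfrak m=\bigoplus_i\mathfrak h(P_i)(n_i)\xrightarrow{\ u\ }\mathfrak h(X).$$
Since $\phi-\Delta$ is supported on $(X\setminus U)\times X$, we have $\phi(\alpha)|_U=\alpha|_U$ for every $\alpha$.

By hypothesis, $\Delta$ is homologous to a sum $\tau=\sum a_j\times a_j'$ of products of algebraic cycles. The endomorphism $v(\Delta-\tau)u$ of $\mathfrak m$ is homologically trivial. The motive $\mathfrak m$ is finite-dimensional, so this endomorphism is nilpotent [Ki, Proposition 7.5]. Hence $\phi(\Delta-\tau)$ is nilpotent.

Homologically trivial classes are killed by $\tau$ and preserved by $\phi$. So $\phi$ acts nilpotently on them. For such a class $\alpha$ and large $k$, we get $\alpha|_U=\phi^k(\alpha)|_U=0$. ∎

*Proof of Theorem A.* Let $X$ be the coarse space of $\overline{\mathcal A}_g$. It is a finite quotient of a smooth projective compactification with level structure.

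Let $\alpha\in CH^*(\mathcal A_g)$ be homologically trivial, and extend it to a class $\bar\alpha$ on $X$. The homology class of $\bar\alpha$ comes from the lowest weight homology of the boundary. By Lemma 6.2, we may subtract a cycle supported on the boundary and so make $\bar\alpha$ homologically trivial. By Theorem 5.1 and Lemmas 6.2 and 6.3, $\alpha=0$.

So the cycle class map is injective. Algebraic classes are pure, and Theorem 6.1(i) gives $CH^*(\mathcal A_g)=R^*(\mathcal A_g)$. The presentations follow from van der Geer's relations, which give $\lambda_2=\lambda_1^2/2$ and $\lambda_4=\mu$. ∎

*Proof of Theorem B.* Let $(h,s)$ be $(3,1)$, $(2,2)$ or $(1,3)$. Using one marking as base point, Abel–Jacobi sums of $h$ points give a proper surjection $\mathcal M^{ct}_{h,hs+1}\to\mathcal X_h^s$ from the moduli of curves of compact type. By (1) and Lemma 2.1, every boundary stratum of $\overline{\mathcal A}_4$ has (Ab). With Theorem 5.1, $\overline{\mathcal A}_4$ has (Ab). The cycle class map is surjective by Lemma 6.2, and injective by Lemma 6.3 with $U=X$. ∎
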